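\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Pile}{\mathbf{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Ind}[1]{\mathbf{1}_{\{#1\}}}

\title{\bf The scaling limit of rooted directed animals on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
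We prove that a uniform directed animal with $n$ vertices, contracted by $\sqrt n$ horizontally and by a suitable $h(n)$ vertically, converges in law to a random compact set. The function $h$ is regularly varying with index $\nu\in[7/12,1)$, so the height exponent exists and is non-trivial. This sharpens the sausaging theorem of H\'enard, Maurel-Segala and Singh: the height of a sausage has a regularly varying tail of index $-1/(2\nu)$. We also settle three of their conjectures. The height of the Boltzmann half-pyramid is attracted to a stable law of index in $(1/2,1)$, and the infinite half-pyramid has the sausaging property. The layer process of the infinite pyramid, conjectured to be transient, is recurrent.
\end{abstract}

\noindent\textbf{AMS Classification 2020:} Primary 82B41; 60K35; Secondary 60F17; 60G50.

\tableofcontents

\section{Introduction}

Consider the rotated square lattice $\{(x,y)\in\Z\times\N : x+y \text{ even}\}$. A rooted directed animal, or \emph{pyramid}, is a subset that contains the origin and, along with each of its other vertices $(x,y)$, at least one of the parents $(x\pm1,y-1)$. Its height $\hgt(\cdot)$ is the largest $y$-coordinate of its vertices.

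The area and the width of pyramids are well understood, thanks to Dhar's exact solution \cite{Dhar} and Viennot's heaps of pieces \cite{Viennot}. The height is not. Nadal, Derrida and Vannimenus \cite{NDV} predicted in 1982 that a pyramid with $n$ vertices has typical height $n^{\nu}$ with $\nu\approx0.818$, and Conway and Guttmann \cite{CG} later estimated $\nu\approx 0.8172$. We know of no earlier proof that $\nu$ exists, nor of any improvement on the obvious exponents $1/2$ and $1$.

H\'enard, Maurel-Segala and Singh \cite{HMS} encoded pyramids by a random walk and constructed two local limits: the uniform infinite pyramid (UIP) and its non-negative version (UIP+). Their main geometric result is the \emph{sausaging} of the UIP: the first positive height $T$ at which it has a single vertex is a.s.\ finite, and $\E[T]=\infty$. They made three conjectures. First, the height $H$ of the Boltzmann half-pyramid (BHP) is attracted to a stable law of index in $(1/2,1)$. Second, the UIP+ also has the sausaging property. Third, the Markov chain formed by the layers of the UIP is transient.

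Here we go from the local limit to the scaling limit, and we decide the three conjectures.

\subsection{Outline of the paper}

Section \ref{sec:chains} expresses heights as last passage times along the encoding walk and defines coarse versions of these times. Section \ref{sec:scales} contains the main step: the fine and the coarse times are asymptotically proportional, uniformly in the mesh. The coarse times have Brownian limits, which leads in Section \ref{sec:limit} to the following result.

\begin{theorem*}[Theorem \ref{thm:limit}]
There is a function $h$, regularly varying with index $\nu\in[7/12,1)$, such that the image of a uniform pyramid with $n$ vertices under $(x,y)\mapsto(x/\sqrt n,y/h(n))$ converges in law for the Hausdorff distance. The limit has a positive and finite height.
\end{theorem*}

In Section \ref{sec:saus} we return to the local limits. Put $\alpha=1/(2\nu)\in(1/2,6/7]$.

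\begin{theorem*}[Theorems \ref{thm:tails}, \ref{thm:rec} and \ref{thm:plus}]\mbox{}
\begin{enumerate}
\item Both $\P(T>n)$ and $\P(H>n)$ are regularly varying with index $-\alpha$.
\item The layer process of the UIP is recurrent.
\item Almost surely, the UIP+ has infinitely many layers with a single vertex.
\end{enumerate}
\end{theorem*}

Thus the first two conjectures are true and the third is false. The appendix, Section \ref{sec:app}, proves an invariance principle. It uses nothing beyond Lemma \ref{lem:cone}.

\subsection{Additional comments}

The encoding, the Markov kernels and the martingales used below are those of \cite{HMS}. The plan of Section \ref{sec:scales} is to compare two distances up to constants and then show that the optimal constants coincide. We take this plan from the work of Gwynne and Miller \cite{GM} on the Liouville quantum gravity metric. To improve the constants we resample the environment along a geodesic, an idea of van den Berg and Kesten \cite{BK}; see \cite{AV} for exponential bounds in that setting. What makes the resampling simple here is that the walk moves to the right by unit steps only.

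The appendix is a variant of the approximation of skew Brownian motion by Harrison and Shepp \cite{HS}, and the limiting order is related to the flow studied in \cite{BC}. Scaling limits of longest directed paths, with exact exponents, are known for Brownian separable permutons \cite{ABBDS} and bipolar-oriented triangulations \cite{BG}. These results rely on exact decompositions specific to those models, and we do not use them.

We do not determine the value of $\nu$, nor whether $h(n)/n^\nu$ converges. Our limit is a subset of the plane, so the question raised in \cite{HMS} about the Gromov--Hausdorff topology remains open.

\section{Chains of the animal walk}\label{sec:chains}

Unless stated otherwise, $c$ and $C$ are universal positive constants whose values may change from line to line.

\subsection{The encoding}\label{sec:enc}

The \emph{animal walk} $S$ starts from $0$ and has i.i.d.\ steps with law $\mu_k=2^k/3$ for $k\in\{1,-1,-2,\dots\}$. It is centered and skip-free to the right, and its undershoots are geometric with mean $2$. Hence
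\begin{equation}\label{eq:ruin}
\P_a(S\text{ hits }x\text{ before becoming negative})=\frac{a+2}{x+2},\qquad 0\le a\le x.
\end{equation}
An \emph{excursion} is a copy of $S$ killed when it first goes below its starting point. \emph{Dropping dominoes} along a sequence $(x_k)$ produces the vertices $(x_k,y_k)$, where $y_0=0$ and
\begin{equation}\label{eq:drop}
y_k=1+\max\{y_i: i<k,\ |x_i-x_k|=1\}.
\end{equation}
We use the following results of \cite[Sections 2 and 3]{HMS}.
\begin{itemize}
\item Dropping dominoes along one excursion from $0$ gives the BHP. Dropping them along a concatenation of independent excursions started from $0,-1,-2,\dots$ gives the UIP. The law of the UIP is invariant under $x\mapsto-x$.
\item Let $\Pile_b$ be the pyramid built by the first $b$ excursions and $\tau_b=|\Pile_b|$. Every finite pyramid $\C$ satisfies $\sum_{b\ge1}\P(\Pile_b=\C)=3^{-|\C|}$. Moreover $\P(\tau_1=n)\sim cn^{-3/2}$ and
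\[
q(n):=\P(\tau_b=n\text{ for some }b)\sim(3\pi n)^{-1/2}.
\]
\item If each excursion is conditioned to stay non-positive, one obtains the mirror image of the UIP+.
\end{itemize}

\subsection{Definitions and notations for chains}

A \emph{chain} is a sequence of times $k_0<\dots<k_p$ with $|S_{k_{i+1}}-S_{k_i}|=1$ for all $i$. We write $u\lhd v$ if a chain goes from $u$ to $v$, allowing $u=v$. We call $S_k$ the \emph{column} of $k$. Since $S$ is skip-free to the right and has no zero step,
\begin{equation}\label{eq:free}
u\le v\ \text{ and }\ S_u\le S_v\quad\Longrightarrow\quad u\lhd v.
\end{equation}
A chain is \emph{saturated} if it is maximal for inclusion among chains with the same endpoints.

Let $\pi$ be a word in the letters $\pm$, with $|\pi|_+$ letters $+$, and let $w\ge1$ be an integer. The \emph{greedy chain} from $u$ along $\pi$ at scale $w$ makes $w$ unit steps in the direction of each successive letter, each step at the earliest possible time. Its endpoint is denoted by $u^\pi$. This is a stopping time when $u$ is one. Induction on the unit steps gives:
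\begin{itemize}
\item[(G)] If a chain starts in column $S_u$ at a time $\ge u$ and visits successively the columns $S_u+w(\pi_1+\dots+\pi_i)$, then its endpoint $v$ satisfies $u^\pi\lhd v$.
\end{itemize}
Let $\sigma_b$ be the time $0^-$ at scale $b$. Thus $\sigma_0=0$ and $\sigma_{b+1}$ is the first visit to $-b-1$ after $\sigma_b$. When $0\lhd k$, let $y_k$ be the largest number of steps of a chain from $0$ to $k$.

\begin{lemma}[\textbf{The UIP inside the walk}]\label{lem:cone}
For $\sigma_b\le k<\sigma_{b+1}$, we have $0\lhd k$ if and only if $S_k\ge-b$. The points $(S_k,y_k)$ with $0\lhd k$ form a UIP, and those with $k<\sigma_b$ form $\Pile_b$. For $x\ge1$ and $0\le b\le a$,
\begin{equation}\label{eq:descent}
\P(-a\le S_k<x\text{ for all }k\le\sigma_b)=\frac{x(x+1)}{(x+b)(x+b+1)}\cdot\frac{a-b+1}{a+1}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:free} and (G). After $\sigma_b$ the walk makes an excursion from $-b$, then stays below $-b$ until $\sigma_{b+1}$. These excursions are independent, and \eqref{eq:drop} is the recursion for longest chains. This proves the second claim.

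By \eqref{eq:ruin}, the excursion from $-i$ avoids $x$ with probability $\frac{x+i}{x+i+2}$. Averaging \eqref{eq:ruin} over the undershoot, the walk then reaches $-i-1$ without going below $-a$ with probability $\frac{a-i}{a-i+1}$. Multiply over $0\le i<b$.
\end{proof}

We identify the vertices of the UIP with the corresponding times. Vertices in adjacent columns are ordered in the same way by time and by height. So the order $\lhd$ on the UIP is determined by the set of vertices, and it is preserved by reflection.

\begin{definition}[\textbf{Passage times at scale $w$}]
List the multiples of $w$ visited by a chain $\gamma$, deleting immediate repetitions. The signs of the increments form a word $\pi$, the \emph{trace} of $\gamma$, and we set $\ell_w(\gamma)=|\pi|_+$. Let $d_w(u,v)$ be the maximum of $\ell_w$ over chains from $u$ to $v$, and $M_w(I)$ its maximum over chains within the time interval $I$. For real $R\ge w$, put
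\[
g_w(R)=\E\, M_w[0,R^2].
\]
\end{definition}

The length $\ell_w$ is monotone under inclusion and superadditive under concatenation. Cutting a chain in two loses at most one unit. Nothing is lost if the two parts share a point whose column is in $w\Z$. Note also that
\begin{equation}\label{eq:yd}
y_k=2d_1(0,k)-S_k .
\end{equation}

An \emph{$r$-ascent} is a time interval $[a,a']$ with $S_a\in r\Z$, $S_{a'}=S_a+r$ and $S_a<S_k<S_{a'}$ for $a<k<a'$. It \emph{lies between} $u$ and $v$ if $u\lhd a$ and $a'\lhd v$. By \eqref{eq:free}, some $r$-ascent lies between $u$ and $v$ whenever $u\le v$, $S_u\le jr$ and $S_v\ge(j+1)r$ for an integer $j$. Hence one lies between $u$ and $v$ if and only if $d_r(u,v)\ge1$.

The \emph{shape} of the ascent is the path $\omega=(S_{a+k}-S_a)_{0\le k\le a'-a}$. If $w$ divides $r$, then $d_w(a,a')=M_w[a,a']$ depends only on the shape, and we write it $M_w(\omega)$.

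Number the $r$-ascents $[a_i,a_i']$ in order; their interiors are disjoint. The probability of a path is a product over its steps, so the shape of the $i$-th ascent is independent of the pair formed by the path before $a_i$ and the path after $a_i'$. Its law does not depend on $i$. With $a'_0=0$, the variables $(a'_{i+1}-a'_i)/r^2$ are i.i.d. Uniformly in $r$, they have exponential tails and exceed $c$ with probability at least $c$.

\subsection{First estimates}

\begin{lemma}\label{lem:basic}
Let $R\ge w$ and $K\ge1$.
\begin{enumerate}
\item We have $g_w(R)\ge c$, $g_w(w)\le C$ and $g_w(KR)\le CK^2g_w(R)$.
\item From any starting point, $\E\exp(cM_w[0,R^2]/g_w(R))\le2$, and every stopping time $\tau$ satisfies $\E M_w[0,\tau]\le C(1+\E\tau/R^2)g_w(R)$.
\item For a universal integer $A_0$, with probability at least $c$ we have both $M_w[0,R^2]\ge g_w(R)/2$ and $\max_{k\le R^2}|S_k|<A_0R$.
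\end{enumerate}
\end{lemma}

\begin{proof}
The walk hits $w$ by time $w^2$ with probability at least $c$, and $M_w$ is at most the number of $w$-ascents. This gives the first two bounds. By waiting for the first visit to $w\Z$, we see that $M=M_w[0,R^2]$ is stochastically largest when the walk starts from $0$. Cutting time into blocks of length $\lfloor R^2\rfloor$ then gives the third bound, and also the bound for stopping times.

The Markov property at the first time $M_w[0,\cdot]$ equals $i$ gives $\P(M\ge i+j)\le\P(M\ge i)\P(M\ge j)$. Since $\P(M\ge2g_w(R))\le1/2$, the exponential moment follows. Item 3 follows from the inequalities of Paley--Zygmund and Kolmogorov.
\end{proof}

\begin{lemma}[\textbf{Lower tail}]\label{lem:low}
For each $\eps>0$ there is $\eta>0$ such that, whenever $w$ divides $r$, the first visit $0^+$ to $r$ satisfies $\P(d_w(0,0^+)<\eta g_w(r))\le\eps$. Moreover $\P(y_{\sigma_r}<\eta g_1(r))\le\eps$.
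\end{lemma}

\begin{proof}
Fix a large integer $j$. If $r<2A_0jw$, then $d_w(0,0^+)\ge1\ge cj^{-2}g_w(r)$. Otherwise let $\rho=w\lfloor r/(2A_0jw)\rfloor$. For $1\le i\le j$, consider the event of Lemma \ref{lem:basic}.3 at scale $\rho$, for the walk restarted at its first visit to $(2i-1)A_0\rho$. This event is decided by the first visit to $2iA_0\rho$, so the $j$ events are independent. On any of them, \eqref{eq:free} gives $d_w(0,0^+)\ge g_w(\rho)/2\ge cj^{-2}g_w(r)$. All of them fail with probability at most $(1-c)^j$.

Finally, $\sigma_r$ and $0^+$ are the lowest vertices of the UIP in columns $-r$ and $r$. By symmetry their heights have the same law.
\end{proof}

\begin{lemma}[\textbf{Superlinear growth}]\label{lem:super}
For $R\ge w$, we have $g_w(R)\ge c(R/w)^{7/6}$.
\end{lemma}

\begin{proof}
An \emph{$x$-crossing} is an excursion conditioned to rise by $x$ and stopped when it does. Let $f(x)$ be the expectation of $d_w$ between its endpoints, minimized over the starting column. The first time $S$ exceeds its running minimum by $x$ has mean at most $Cx^2$, and it ends an $x$-crossing. So $f(x)\le Cg_w(x)$ for $x\ge w$.

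Take an $x$-crossing and measure columns from its starting point. Put $a=\lfloor x/2\rfloor$ and $x'=x-a$. The path up to its first visit to $a$ is an $a$-crossing. From that time, run the greedy chain to the left, and let $Y$ be the number of steps it completes before the walk hits $x$. Given $Y$, the path after the last of these steps is an $(x'+Y)$-crossing. Therefore
\begin{equation}\label{eq:rec}
f(x)\ge f(a)+\E[f(x'+Y);\,Y<a].
\end{equation}
By \eqref{eq:ruin} and \eqref{eq:descent}, for $0\le b\le a$,
\[
\P(Y\ge b)=\frac{x'(x'+1)}{(x'+b)(x'+b+1)}\cdot\frac{a-b+1}{a+1}\cdot\frac{a-b+2}{a+2}.
\]
Thus $Y/a$ converges in law to a variable $U$ with $\P(U\ge s)=(\frac{1-s}{1+s})^2$ on $[0,1]$. Its mean is $3-4\ln2>0.22$. With $z=7/6$,
\[
1+\E(1+U)^z\ge2+0.22\,z>2.25>2^z .
\]
Hence there is a universal integer $x_0\ge2$ such that $a^z+\E[(x'+Y)^z;Y<a]\ge x^z$ for $x\ge x_0$. For $x_0w\le x\le2x_0w$ we have $f(x)\ge1\ge(x/(2x_0w))^z$. By \eqref{eq:rec} and induction, $f(x)\ge(x/(2x_0w))^z$ for all $x\ge x_0w$. Bounded values of $R/w$ are covered by Lemma \ref{lem:basic}.
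\end{proof}

\begin{lemma}[\textbf{Tall ascents}]\label{lem:tall}
The shape $\omega$ of an $r$-ascent satisfies $\E M_w(\omega)\le Cg_w(r)$ when $w$ divides $r$. For each $A$ there is $p>0$ such that $\P(M_1(\omega)\ge Ag_1(r))\ge p$ for all large $r$.
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{lem:basic}.2 with $\tau=a_1'$. After its first visit to $\lfloor r/2\rfloor$, the shape is a walk conditioned to hit $r$ while staying positive. From $\lfloor r/2\rfloor$, ask an unconditioned walk to perform the following round without leaving $(0,r)$:
\begin{itemize}
\item realize the event of Lemma \ref{lem:basic}.3 with $w=1$ and $R=r/(4A_0)$;
\item reach $\lceil3r/4\rceil$, complete a greedy chain from there to $\lfloor r/4\rfloor-1$, and return to $\lfloor r/2\rfloor$.
\end{itemize}
By \eqref{eq:ruin} and \eqref{eq:descent}, the probability of performing $j$ rounds and then hitting $r$ while staying positive is at least $c^{j+1}$. By \eqref{eq:free}, the chains found in successive rounds can be joined through the greedy chains. On this event $M_1(\omega)\ge cjg_1(r)$.
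\end{proof}

\section{Changing the scale}\label{sec:scales}

In this section $w$ divides $r$, $K\ge1$ is real and $\theta=K^{11/10}$. An event has \emph{overwhelming probability} if the probability of its complement decays faster than any power of $K$, uniformly in $w$ and $r$. For instance, with overwhelming probability,
\begin{equation}\label{eq:range}
\max_{k\le K^2r^2}|S_k|\le r\theta/2\quad\text{and}\quad[0,K^2r^2]\text{ contains at most }CK^2\text{ $r$-ascents.}
\end{equation}

\subsection{Comparison up to constants}

For a chain $\gamma$, let $N_r(\gamma)$ be the largest $N$ for which $\gamma$ contains points $k_0<\dots<k_N$ with an $r$-ascent lying between $k_{i-1}$ and $k_i$ for each $i$. If $\gamma$ goes from $u$ to $v$, then $\ell_r(\gamma)\le N_r(\gamma)\le d_r(u,v)$.

\begin{proposition}[\textbf{Comparison of two scales}]\label{prop:comp}
With overwhelming probability, all saturated chains $\gamma$ and all pairs $u\lhd v$ in $[0,K^2r^2]$ satisfy
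\begin{align}
\ell_w(\gamma)&\le Cg_w(r)\,(N_r(\gamma)+\theta),\label{eq:up}\\
d_w(u,v)&\ge cg_w(r)\,(d_r(u,v)-2\theta).\label{eq:down}
\end{align}
\end{proposition}

\begin{proof}
We work on the event \eqref{eq:range} and write $g=g_w(r)$. Traces and greedy chains are at scale $r$.

\medskip\noindent\textit{Lower bound.}
Suppose $d_r(u,v)=p+1$ with $p\ge\theta$, and take an optimal chain. The first $+$ in its trace provides an ascent $[a_i,a_i']$. The rest of the trace is a word $\pi$ with $|\pi|_+=p$ and length at most $3p$. By (G), $u\lhd a_i'\lhd(a_i')^\pi\lhd v$.

For fixed $i$ and $\pi$, the $d_w$-times of the $+$ portions of this greedy chain are $p$ independent copies of $d_w(0,0^+)$. By Lemma \ref{lem:low}, their sum is below $\eta gp/2$ with probability at most $2^p\eps^{p/2}$. There are at most $CK^28^{p}$ pairs $(i,\pi)$. Taking $\eps$ small and summing over $p\ge\theta$ proves \eqref{eq:down}.

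\medskip\noindent\textit{Upper bound.}
We cover chains by blocks of time, which are specified by words in $\{+,-,0\}$. A word acts on a state $(t,z)\in\N\times r\Z$ as follows. The letters $\pm$ change $z$ into $z\pm r$. The letter $0$ finds the first time $s\ge t$ with $|S_s-z|<r$, selects the block $[s,s+Ar^2)$ and changes $t$ into $s+Ar^2$. Here $A$ is a large universal integer.

Call the block \emph{good} if it contains the greedy chain from $s$ along two letters $+$ followed by five letters $-$. By Lemma \ref{lem:inv}, the duration of this chain divided by $r^2$ is tight. So we can choose $A$ to make the conditional probability that a block is bad, given the past at time $s$, as small as we wish.

Fix a word of length $m$ and an initial state. By the Markov property, Lemma \ref{lem:basic}.2 and Chernoff's bound, except with probability $2\cdot6^{-m}$, at most $m/4$ blocks are bad and $\sum(M_w(\text{block})+1)\le Cgm$. Sum over the $3^m$ words, over $m\ge K$, and over initial states with $t\in r^2\N\cap[0,K^2r^2]$ and $|z|\le2r\theta$. Shorter words can be padded. Thus, with overwhelming probability, for all these states and all words of any length $m$,
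\begin{equation}\label{eq:words}
\#\{\text{bad blocks}\}\le\frac{m+K+1}4,\qquad\sum(M_w(\text{block})+1)\le Cg(m+K).
\end{equation}

Let $\gamma$ be a saturated chain starting at $u$. The \emph{center} of a point of $\gamma$ is the last multiple of $r$ visited by $\gamma$ up to that point, or $r\lfloor S_u/r\rfloor$ if there is none. It is at distance less than $r$ from the column of the point. Start from $t=r^2\lfloor u/r^2\rfloor$ and the center of $u$. As long as $\gamma$ has a point at a time $\ge t$, take the first one, write down with letters $\pm$ the changes of center not yet recorded up to this point, and then write $0$.

The selected blocks cover $\gamma$, and the first one contains $u$. Let the word have $p$ letters $0$ and $p'$ other letters. By \eqref{eq:range} and \eqref{eq:words},
\begin{equation}\label{eq:pp}
p'\le2N_r(\gamma)+C\theta,\qquad\ell_w(\gamma)\le Cg(p+p'+K).
\end{equation}

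Consider a good block, other than the first block, whose letter is immediately followed by another $0$. Let $k$ be the last point of $\gamma$ before the block and $k'$ the first point after it. Then $S_k\le z+r$ and $S_{k'}>z-r$. The block contains a chain from a column above $z+r$ to a column below $z-2r$. By \eqref{eq:free}, this chain can be inserted between $k$ and $k'$, and an $r$-ascent lies between its endpoint and $k'$. Since $\gamma$ is saturated, $k$ and $k'$ are not consecutive in $\gamma$, so the block contains a point of $\gamma$.

If we keep every second block of this kind, the intervals $[k,k']$ therefore have disjoint interiors. Hence
\[
2N_r(\gamma)\ge p-p'-2-(p+p'+K+1)/4 .
\]
Together with \eqref{eq:pp}, this proves \eqref{eq:up}.
\end{proof}

\begin{corollary}\label{cor:mult}
If $w$ divides $r$ and $R\ge r$, then $c\,g_w(r)g_r(R)\le g_w(R)\le Cg_w(r)g_r(R)$. In particular, $g_w(R)\ge c(R/r)^{7/6}g_w(r)$.
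\end{corollary}

\begin{proof}
Put $K=R/r$. For bounded $K$, use Lemma \ref{lem:basic}. For large $K$, Lemma \ref{lem:super} gives $\theta=o(g_r(R))$. Each of $M_w[0,R^2]$ and $M_r[0,R^2]$ is at least half its mean with probability at least $c$. Combine this with Proposition \ref{prop:comp} and take expectations.
\end{proof}

\subsection{Rewarding a family of ascents}

Fix a set $\G$ of shapes of $r$-ascents and write again $g=g_w(r)$. A chain \emph{collects} an ascent if it contains both of its endpoints and the shape belongs to $\G$. Let $n(\gamma)$ be the number of ascents collected by $\gamma$. The \emph{$t$-value} of $\gamma$ is $\ell_w(\gamma)/g+t\,n(\gamma)$, and $D_t(u,v)$ is the largest $t$-value of a chain from $u$ to $v$. Thus $D_0=d_w/g$.

\begin{proposition}[\textbf{Strict gain}]\label{prop:gain}
There is a universal $t_0\ge1$ with the following property. For all $p>0$ and $A_1<\infty$ there is $\delta\in(0,1)$ such that, if $\G$ has probability at least $p$ and $M_w(\omega)\le A_1g$ on $\G$, then with overwhelming probability (uniformly in such $\G$),
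\[
D_{2t_0}(u,v)\ge(1+\delta)D_0(u,v)-C\theta\qquad\text{for all }u\lhd v\le K^2r^2 .
\]
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the event that \eqref{eq:range} holds, that the first $CK^2$ ascents end before time $(C'Kr)^2$, and that \eqref{eq:up} holds with $C'K$ in place of $K$. For a suitable universal $C'$, it has overwhelming probability.

We first take $u=a_i'$ and $v=a_j$ for fixed $i<j\le CK^2$, and write $D_t=D_t(u,v)$, with $D_t=-\infty$ if no chain joins them. Let $m$ be at least a large constant times $\theta$. The constants $t_0$, $L$ and $\delta$ are chosen below, in this order. For integers $0\le s\le\delta m/L$, put
\[
\mathcal B_s=\{m-sL\le D_0\le2m+sL,\quad D_{2t_0}-D_0\le2\delta m+2sL\}.
\]
If $\delta\le1/10$, then on $\mathcal B_s$ we have $D_{2t_0}\le3m$, and every chain $\gamma$ attaining $D_{t_0}$ satisfies
\begin{equation}\label{eq:few}
t_0\,n(\gamma)\le D_{2t_0}-D_{t_0}\le4\delta m,\qquad\ell_w(\gamma)/g\ge m/2 .
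\end{equation}

\medskip\noindent\textit{Step 1: many ascents are available.}
For $u\lhd k\lhd v$, put $F_t(k)=D_t(u,k)$ and $G_t(k)=D_t(k,v)$. These functions are monotone for $\lhd$. Call an ascent \emph{available} if it lies between two such times $k\lhd k'$ for which
\begin{gather}
F_t(k')-F_t(k)\le C_0,\quad G_t(k)-G_t(k')\le C_0\qquad\text{for }t\in\{0,t_0,2t_0\},\label{eq:av1}\\
D_{t_0}\le F_{t_0}(k')+G_{t_0}(k')+1/g.\label{eq:av2}
\end{gather}
We claim that, for a universal $C_0$ and small $\delta$, at least $cm$ ascents are available on $\mathcal B_s\cap\mathcal E$.

Take a saturated chain $\gamma$ attaining $D_{t_0}$. By \eqref{eq:up} and \eqref{eq:few}, $N=N_r(\gamma)\ge cm$. Let $k_0<\dots<k_N$ be the corresponding points. The six functions in \eqref{eq:av1} take values in $[0,3m]$, so \eqref{eq:av1} fails for at most $18m/C_0$ of the pairs $(k_{l-1},k_l)$. Cutting $\gamma$ at $k_l$ proves \eqref{eq:av2}, unless $k_l$ is interior to a collected ascent. Each ascent has at most one $k_l$ in its interior, so this excludes at most $4\delta m$ pairs. The claim follows, and $C_0$ does not depend on $t_0$.

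Fix a universal $C_1\ge2C_0+2/g$ and set $t_0=C_1+1$ and $L=C_1+C_0+A_1+2t_0$.

\medskip\noindent\textit{Step 2: changing one shape.}
Let $[a,a']$ be available and put $\Sigma_t=F_t(k)+G_t(k')$. Replace the shape of this ascent by an arbitrary shape $\omega$, identifying the times outside $(a,a')$ in the two paths. Chains that avoid $[a,a']$ keep their values. A chain through $k,a,a',k'$ achieves a $t$-value of at least
\begin{equation}\label{eq:lowval}
\Sigma_t+M_w(\omega)/g+t\Ind{\omega\in\G}.
\end{equation}

Conversely, take a chain from $u$ to $v$ that meets $[a,a']$. Let $e$ be its last point $\le a$ and $e'$ its first point $\ge a'$. Then $S_e\le S_{a'}+1$ and $S_{e'}\ge S_a-1$. So, in the original path, $e\lhd a'\lhd k'$ and $k\lhd a\lhd e'$. By \eqref{eq:av1}, the parts of the chain up to $e$ and from $e'$ on have total value at most $\Sigma_t+2C_0$. The whole chain thus has $t$-value at most
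\begin{equation}\label{eq:upval}
\Sigma_t+C_1+M_w(\omega)/g+t\Ind{\text{it collects }[a,a']}.
\end{equation}

The original shape satisfies $M_w/g\le F_0(k')-F_0(k)\le C_0$. For this shape and for every $\omega\in\G$, the best $t$-value among chains meeting $[a,a']$ is therefore in $[\Sigma_t,\Sigma_t+L]$. So substituting any $\omega\in\G$ changes $D_0$ and $D_{2t_0}$ by at most $L$, and turns a path in $\mathcal B_s$ into a path in $\mathcal B_{s+1}$.

After the substitution, the ascent is \emph{forced}, meaning that every chain attaining $D_{t_0}$ collects it. Indeed, the $t_0$-value of a chain that does not collect it is at most $\Sigma_{t_0}+C_1+M_w(\omega)/g$. This follows from \eqref{eq:upval} if the chain meets $[a,a']$, and from \eqref{eq:av1} and \eqref{eq:av2} otherwise. As $t_0>C_1$, this is less than \eqref{eq:lowval}.

\medskip\noindent\textit{Step 3: counting.}
The shape of the $l$-th ascent is independent of the rest of the path. By Step 2,
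\[
p\,\P(\mathcal B_s,\text{ ascent $l$ is available})\le\P(\mathcal B_{s+1},\text{ ascent $l$ is forced}).
\]
Summing over $l$ and using Step 1 and \eqref{eq:few}, we get $p\,cm\,\P(\mathcal B_s\cap\mathcal E)\le4\delta m\,\P(\mathcal B_{s+1})$. For $\delta\le cp/8$, this gives $\P(\mathcal B_s)\le\P(\mathcal E^c)+\frac12\P(\mathcal B_{s+1})$. Hence
\[
\P(\mathcal B_0)\le2\P(\mathcal E^c)+2^{-\lfloor\delta m/L\rfloor}.
\]
On $\mathcal E$ we have $D_0\le CK^2$. A union bound over $i$, $j$ and dyadic $m\in[C\theta,CK^2]$ proves the proposition for the pairs $(a_i',a_j)$.

\medskip\noindent\textit{Step 4: arbitrary endpoints.}
Let $\gamma$ be a saturated chain attaining $D_0(u,v)$. If $N_r(\gamma)\le1$, then $D_0(u,v)\le C\theta$ and there is nothing to prove. Otherwise, let $k$ be the first point of $\gamma$ such that some ascent $i$ lies between $u$ and $k$. Let $k'$ be the last point such that some ascent $j$ lies between $k'$ and $v$. Then $k\le k'$, and $N_r$ vanishes on the parts of $\gamma$ strictly before $k$ and strictly after $k'$. By \eqref{eq:up}, $D_0(a_i',a_j)\ge D_0(u,v)-C\theta$. Since $D_{2t_0}(u,v)\ge D_{2t_0}(a_i',a_j)$, the proof is complete.
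\end{proof}

\subsection{Asymptotic proportionality}

\begin{proposition}[\textbf{Fine and coarse times agree}]\label{prop:prop}
For every $t\ge1$, as $R/w\to\infty$ and uniformly in $w$,
\[
\E\max_{u\lhd v\le tR^2}\left|\frac{d_1(u,v)}{g_1(R)}-\frac{d_w(u,v)}{g_w(R)}\right|\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Put $d=d_1/g_1(w)$ and $d'=d_w$. Let $c_*<C_*$ be the constants of Proposition \ref{prop:comp}. Call $\lambda>0$ \emph{attainable} if the following holds for every $\eps>0$, once $R/w$ is large enough. There are deterministic $x\le y$ in $[c_*,C_*]$, which may depend on $R$, $w$ and $\eps$, such that $y-x\le\lambda$ and, with probability at least $1-\eps$,
\begin{equation}\label{eq:sandwich}
x\,d-\eps g_w(R)\le d'\le y\,d+\eps g_w(R)\qquad\text{on all pairs }u\lhd v\le R^2 .
\end{equation}
By Proposition \ref{prop:comp} for the scales $1$ and $w$, and by Lemma \ref{lem:super}, $C_*-c_*$ is attainable. Fix $\lambda_0>0$. We find $\kappa=\kappa(\lambda_0)>0$ such that $\max(\lambda-\kappa,\lambda_0)$ is attainable whenever $\lambda$ is. By iteration, every positive number is then attainable.

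Given $\eps$, take $K$ large, then $\eps'$ small, then $R/w$ large. Let $x,y$ satisfy \eqref{eq:sandwich} with $\eps'$, and $y-x\le\lambda$. We may assume $y-x\ge\lambda_0$. Put $r=w\lceil R/(Kw)\rceil$, so that $R\le Kr\le2R$. For a shape $\omega$ of an $r$-ascent, let $d(\omega)$ and $d'(\omega)$ be the passage times between its endpoints.

Let $A$ be a large universal constant. By Lemma \ref{lem:tall} and Corollary \ref{cor:mult}, there are $p$ and $A_1$, depending only on $\lambda_0$, such that with probability at least $2p$,
\[
d(\omega)\ge\frac{2A}{\lambda_0}g_w(r),\qquad M_1(\omega)\le A_1g_1(r),\qquad M_w(\omega)\le A_1g_w(r).
\]
Split these shapes according to whether $d'(\omega)\ge\frac{x+y}2d(\omega)$. We obtain a set $\G$ of probability at least $p$ such that either
\[
\text{(a)}\ \ d'\ge x\,d+Ag_w(r)\ \text{ on }\G,\qquad\text{or}\qquad\text{(b)}\ \ y\,d\ge d'+Ag_w(r)\ \text{ on }\G.
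\]
Let $\delta=\delta(p,A_1)$ be given by Proposition \ref{prop:gain}.

In case (a), apply that proposition to the scales $1$ and $r$, and recall that $g_1(r)\le Cg_1(w)g_w(r)$. With probability close to $1$, each pair $u\lhd v\le R^2$ is joined by a chain $\gamma$ which collects $n\le CK^2$ ascents and satisfies
\[
\ell_1(\gamma)/g_1(w)+Cn\,g_w(r)\ge(1+\delta)d(u,v)-C\theta g_w(r).
\]
Cut $\gamma$ at the endpoints of the collected ascents. Use (a) on these ascents and \eqref{eq:sandwich} on the $n+1$ other pieces. If $A$ is large enough, superadditivity of $d'$ gives
\begin{align*}
d'(u,v)&\ge x\,\ell_1(\gamma)/g_1(w)+An\,g_w(r)-(n+1)\eps'g_w(R)\\
&\ge x(1+\delta)d(u,v)-C\theta g_w(r)-CK^2\eps'g_w(R).
\end{align*}
By Corollary \ref{cor:mult}, $\theta g_w(r)\le CK^{-1/15}g_w(R)$. The two errors are thus less than $\eps g_w(R)$ in total, and \eqref{eq:sandwich} holds with $x(1+\delta)$ in place of $x$.

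In case (b), apply Proposition \ref{prop:gain} to the scales $w$ and $r$. The cuts are at multiples of $w$, so they do not reduce $\ell_w$. The same computation gives $y\,d\ge(1+\delta)d'-\eps g_w(R)$, and \eqref{eq:sandwich} holds with $y/(1+\delta)$ in place of $y$. In both cases $\kappa=\min(\lambda_0,c_*\delta/2)$ works.

Now use \eqref{eq:sandwich} at scale $\sqrt t\,R$ with $\lambda$ and $\eps$ tending to $0$. By the uniform integrability in Lemma \ref{lem:basic}, there is $x=x(R,w)$ with $\E\max_{u\lhd v\le tR^2}|d'-x\,d|=o(g_w(R))$. Comparing the expected maxima of $d'$ and $x\,d$ over $[0,R^2]$ gives $x\,g_1(R)/g_1(w)\sim g_w(R)$. This identifies the normalization.
\end{proof}

\section{Scaling limit of directed animals}\label{sec:limit}

Set $h(n)=2g_1(\sqrt n)$. For a finite pyramid $\C$, let $\Res_n(\C)$ be the pair formed by the image of $\C$ under $(x,y)\mapsto(x/\sqrt n,y/h(n))$ and the measure giving mass $1/n$ to each point of this image. Pairs of a compact set and a finite measure form a complete separable space under the sum of the Hausdorff and Prokhorov distances.

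\begin{theorem}[\textbf{Scaling limit of finite pyramids}]\label{thm:limit}
The function $h$ is regularly varying with index $\nu\in[7/12,1)$. If $\A^n$ is a uniform pyramid with $n$ vertices, then $\Res_n(\A^n)$ converges in law. In particular, $\hgt(\A^n)/h(n)$ converges in law, and the limit lies a.s.\ in $(0,\infty)$.
\end{theorem}

In this section we use one copy of $S$ for each $n$. The copies are coupled so that $S_{\lfloor nt\rfloor}/\sqrt n$ converges a.s., locally uniformly, to a Brownian motion $B$.

\subsection{The height exponent}

\begin{proposition}\label{prop:conv}
For $0\le s<t$, the variable $2M_1[sn,tn]/h(n)$ converges in $L^1$ to an a.s.\ positive limit $\mathcal M[s,t]$. For almost every $t$, the variable $\Ind{0\lhd\lfloor nt\rfloor}\,y_{\lfloor nt\rfloor}/h(n)$ converges in probability.
\end{proposition}

\begin{proof}
Since $M_1$ depends only on increments, we may take $s=0$. Fix an integer $K$, put $w=\lceil\sqrt n/K\rceil$ and let $\zeta_j$ be the first visit to $jw$. By (G),
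\[
M_w[0,tn]=\max\{|\pi|_+: j\in\Z,\ \zeta_j^\pi\le tn\},\qquad d_w(0,k)=\max\{|\pi|_+:0^\pi\lhd k\},
\]
where $\pi$ is empty or ends with $+$. Both $M_w[0,tn]$ and $\max_{k\le tn}|S_k|/w$ are tight. So, outside an event of small probability, only a fixed finite set of pairs $(j,\pi)$ matters.

The times $\zeta_j/n$ converge, because $B$ crosses a level in both directions as soon as it hits it and $S$ is skip-free to the right. By Lemma \ref{lem:inv}, $M_w[0,tn]$ converges in probability, and so does $\Ind{0\lhd\lfloor nt\rfloor}d_w(0,\lfloor nt\rfloor)$ for almost every $t$. By Lemma \ref{lem:basic}, these convergences hold in $L^1$. In particular $g_w(\sqrt n)$ has a positive limit.

Letting $K\to\infty$ in Proposition \ref{prop:prop}, we find that the same quantities at scale $1$, divided by $g_1(\sqrt n)$, are Cauchy in $L^1$. The statement on heights follows from \eqref{eq:yd}, since $\sqrt n=o(h(n))$. Positivity follows from Lemma \ref{lem:low} with $r$ a small multiple of $\sqrt n$.
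\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:limit}]
Taking expectations shows that $h(tn)/h(n)$ has a positive finite limit for every $t>0$. As $h$ is monotone and $h(n+1)\sim h(n)$, it is regularly varying, and $\E\mathcal M[0,t]=t^\nu$. Lemma \ref{lem:super} gives $\nu\ge7/12$ and Lemma \ref{lem:basic} gives $\nu\le1$.

Suppose $\nu=1$. For every integer $J$, both sides of $\mathcal M[0,J]\le\sum_{i<J}\mathcal M[i,i+1]$ have the same mean, so they are equal. Each term is positive. Hence, with probability tending to $1$, a single chain meets all the intervals $[in,(i+1)n]$ with $i<J$.

Let $\rho=\lceil A\sqrt n\rceil$, with $A$ so large that $\P(\max_{k\le2n}|S_k|<\rho)\ge1/2$. Let $u$ be the first visit to $-\rho$ and take $u^-$ at scale $\rho$. By the Markov property and \eqref{eq:descent} with $x\to\infty$, the following three events occur together with probability at least $\frac12\cdot\frac15\cdot\frac12$:
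\begin{itemize}
\item $|S|<\rho$ on $[0,n]$;
\item the first time $\tau\ge u$ at which $S<-5\rho$ precedes $u^-$;
\item $S<-4\rho$ on $[\tau,\tau+2n]$.
\end{itemize}
In that case $u^->\tau+2n$, because $u^-$ is a visit to $-2\rho$. By (G), no chain goes from $[0,n]$ to $[\tau,\tau+2n]$. Since $\tau/n$ is tight, this is a contradiction for large $J$.
\end{proof}

\subsection{The limit of a pile of excursions}

\begin{proposition}\label{prop:pile}
If $b\sim\beta\sqrt n$ with $\beta>0$, then $\Res_n(\Pile_b)$ converges in probability. The limit has a.s.\ positive height.
\end{proposition}

\begin{proof}
The measure in $\Res_n(\Pile_b)$ is the image of Lebesgue measure on $\{t<\sigma_b/n:0\lhd\lfloor nt\rfloor\}$ under the map $t\mapsto(S_{\lfloor nt\rfloor}/\sqrt n,\,y_{\lfloor nt\rfloor}/h(n))$. It converges in probability by Lemma \ref{lem:inv} and Proposition \ref{prop:conv}. The supports are then Cauchy in probability, provided we prove the following.
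\begin{itemize}
\item[($*$)] For each $\eps>0$ there is $\eta'>0$ such that, for large $n$ and with probability at least $1-C\eps$, every vertex of $\Pile_b$ has at least $\eta'n$ vertices of $\Pile_b$ within rescaled distance $C\eps$.
\end{itemize}
Choose $t$ such that $\sigma_b\le tn$ with high probability.

We first show that, for small $\eta\le\eps$ and with high probability, all vertices $u\lhd v$ of $\Pile_b$ satisfy
\begin{equation}\label{eq:slope}
y_v-y_u\le2\eta h(n)\quad\Longrightarrow\quad|S_v-S_u|\le\eps\sqrt n .
\end{equation}
Suppose $S_v-S_u>\eps\sqrt n$. Within $[u,v]$ the walk goes from $S_u$ to $S_v$ while staying in $[S_u,S_v]$, and all times $k$ of this passage satisfy $u\lhd k\lhd v$. By continuity of $B$, with high probability every such passage contains an interval $[isn,(i+1)sn]$, for a small fixed $s$. Then $y_v-y_u\ge M_1[isn,(i+1)sn]$, and the positivity in Proposition \ref{prop:conv} settles this case.

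For the other direction we use symmetry. The vertices outside $\Pile_{b'}$ have height at least $y_{\sigma_{b'}}$. By Lemmas \ref{lem:basic} and \ref{lem:low}, we can choose $A$, and then $b'$ of order $\sqrt n$, such that with high probability the first $Ah(n)$ layers of the UIP contain $\Pile_b$ and are contained in $\Pile_{b'}$. These layers have a symmetric law. So the rightward case for $\Pile_{b'}$ gives the leftward case for $\Pile_b$.

Next apply \eqref{eq:up} with $w=1$, $r=\lceil\sqrt{tn}/K\rceil$ and $K$ large. By Corollary \ref{cor:mult}, $\theta g_1(r)/h(n)$ is as small as we wish. So, with high probability, an $r$-ascent lies between the endpoints of every chain in $[0,tn]$ with at least $\eta h(n)$ steps. By continuity of $B$, with high probability all these ascents last at least $\eta'n$.

Given a vertex $v$ of height at least $\eta h(n)$, follow parents for $\lceil\eta h(n)\rceil$ steps, down to a vertex $u$. The times of an ascent lying between $u$ and $v$ are vertices of $\Pile_b$ with heights in $[y_u,y_v]$. By \eqref{eq:slope} they are all close to $v$. Lower vertices are close to the root by \eqref{eq:slope}, and so is any vertex of height $\lceil\eta h(n)\rceil$. Such a vertex exists with high probability when $\eta$ is small, by Lemma \ref{lem:low} and the bound $\hgt(\Pile_b)\ge y_{\sigma_{b-1}}$. This proves $(*)$ and the positivity of the limiting height.
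\end{proof}

\subsection{The limit of uniform pyramids}

\begin{proof}[End of the proof of Theorem \ref{thm:limit}]
Let $\P^n$ be the law of the excursions conditioned on $\tau_N=n$ for some $N$. Under $\P^n$, the pyramid $\Pile_N$ is distributed as $\A^n$. If $b$ is a stopping index, then on $\{\tau_b<n\}$ the first $b$ excursions have density $q(n-\tau_b)/q(n)$ with respect to $\P$. Under $\P$, the process $\tau_{\lfloor\beta\sqrt n\rfloor}/n$ converges to a stable subordinator of index $1/2$.

Fix $\eps>0$ and let $b=\lfloor\beta\sqrt n\rfloor$. For small $\beta$ and large $n$, the first $b$ excursions under $\P^n$ are within total variation $\eps$ of independent ones. By exchangeability, so are the last $b$. By Proposition \ref{prop:pile} and regular variation, we may also assume that the pyramid built by these last $b$ excursions alone has rescaled mass, width and height at most $\eps$, except with probability $C\eps$.

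Choose in turn $\eta_1$, $b_0=\lfloor\beta_0\sqrt n\rfloor$ and $\eta_2$ so that, with $\P^n$-probability at least $1-C\eps$,
\[
\tau_{N-b}<(1-\eta_1)n<\tau_{N-2b_0}<\tau_{N-b_0}<(1-\eta_2)n .
\]
Let $b^*$ be the first multiple of $b_0$ with $\tau_{b^*}\ge(1-\eta_1)n$. On the above event, $N-b<b^*\le N-b_0$, so $\tau_{b^*}<(1-\eta_2)n$. Starting from a vertex of $\Pile_N\setminus\Pile_{b^*}$, a line of parents stays within the last $b$ excursions until it reaches $\Pile_{b^*}$. Hence $\Res_n(\Pile_N)$ and $\Res_n(\Pile_{b^*})$ are within distance $C\eps$, except with probability $C\eps$.

Under $\P$, Proposition \ref{prop:pile} applied to the multiples of $b_0$ shows that $(\tau_{b^*}/n,\Res_n(\Pile_{b^*}))$ converges in probability, and the first limit has no atoms. On $\{\tau_{b^*}<(1-\eta_2)n\}$, the density equals $(1-\tau_{b^*}/n)^{-1/2}+o(1)$ uniformly. So the $\P^n$-law of $\Res_n(\Pile_{b^*})$, restricted to this event, converges weakly. As $\eps$ is arbitrary, the laws of $\Res_n(\A^n)$ form a Cauchy sequence for the Prokhorov distance. The limiting height is positive by Proposition \ref{prop:pile}, since $\Pile_N$ contains $\Pile_{b^*}$.
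\end{proof}

\section{Sausaging of the local limits}\label{sec:saus}

We recall results from \cite[Sections 4 and 5.2]{HMS}. A set $A=\{a_1<\dots<a_k\}\subset\Z$ is \emph{admissible} if $k\ge1$ and its elements have the same parity. Put
\[
[A]=(A-1)\cup(A+1),\qquad\eta(A)=\prod_{i<k}(a_{i+1}-a_i-1),\qquad e(A)=\frac1{3^{|A|}\eta(A)}.
\]
The layers $(\bar A_n)$ of the UIP form an irreducible Markov chain on admissible sets, with kernel $\bar Q(A,A')=e(A)\eta(A')$ for $\emptyset\ne A'\subset[A]$. The layers of the BHP and of the UIP+ are Markov chains with respective kernels
\begin{equation}\label{eq:kernels}
Q(A,A')=\frac{\min A'+1}{\min A+1}\,\bar Q(A,A'),\qquad\bar Q^+(A,A')=\frac{\max A'+2}{\max A+2}\,Q(A,A')
\end{equation}
for $\emptyset\neq A'\subset[A]\cap\N$, and $Q(A,\emptyset)=e(A)/(\min A+1)$.

Let $L_n=\min\bar A_n$, $R_n=\max\bar A_n$ and $\Lambda_n=\sum_{k<n}e(\bar A_k)$. The three processes
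\begin{equation}\label{eq:mart}
R_n-\Lambda_n,\qquad L_n+\Lambda_n,\qquad L_nR_n-\Lambda_n
\end{equation}
are martingales. Finally, $T=\inf\{n\ge1:|\bar A_n|=1\}$ is a.s.\ finite.

We add one observation. From $A$, the chain $\bar Q$ moves to a singleton with probability $|[A]|\,e(A)\ge2e(A)$. Summing $\P(T=k+1)$ over $k$ gives
\begin{equation}\label{eq:comp}
\tfrac13\le\E\Lambda_T\le\tfrac12 .
\end{equation}

\subsection{Heights of a sausage and of the BHP}

Let $W$ be an asymptotic inverse of $b\mapsto h(b^2)$. It is regularly varying with index $\alpha=1/(2\nu)\in(1/2,6/7]$.

\begin{theorem}[\textbf{Sharp sausaging}]\label{thm:tails}
There are constants $c_T,c_H\in(0,\infty)$ such that
\[
\P(T>n)\sim\frac{c_T}{W(n)},\qquad\P(H>n)\sim\frac{c_H}{W(n)} .
\]
In particular, $T$ and $H$ belong to the domain of attraction of a stable law of index $\alpha$.
\end{theorem}

\begin{proof}
Let $\C$ be a pyramid of height $k$ with top layer $A$. Multiplying kernels, the UIP agrees with $\C$ up to height $k$ with probability $3^{-|\C|}/e(A)$. Therefore
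\[
\E\Lambda_{n+1}=\sum_{\C:\,\hgt(\C)\le n}3^{-|\C|}=\sum_{b\ge1}\P(\hgt(\Pile_b)\le n).
\]
By Proposition \ref{prop:pile}, $\hgt(\Pile_b)/h(b^2)$ converges in law to some $\mathcal H\in(0,\infty)$. For $b=\lceil\beta W(n)\rceil$, the summand thus tends to $\P(\beta^{2\nu}\mathcal H\le1)$ for almost every $\beta$. Splitting the excursions into $j$ groups gives $\P(\hgt(\Pile_{jb})\le n)\le\P(\hgt(\Pile_b)\le n)^j$. So the summand is at most $Ce^{-c\beta}$ for large $n$. By dominated convergence,
\[
\E\Lambda_{n}\sim\E[\mathcal H^{-\alpha}]\,W(n),\qquad0<\E[\mathcal H^{-\alpha}]<\infty .
\]
Regeneration at $T$ gives, for $0<s<1$,
\[
\big(1-\E[s^T]\big)\sum_{k\ge0}\E[e(\bar A_k)]s^k=\E\sum_{k<T}e(\bar A_k)s^k .
\]
By \eqref{eq:comp}, the right side has a positive finite limit as $s\uparrow1$. Karamata's Abelian theorem then shows that $(1-\E[s^T])\,W(1/(1-s))$ has a positive finite limit. Since $\alpha<1$, the Tauberian theorem \cite[Corollary 8.1.7]{BGT} gives the claim for $T$.

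We turn to $H$. The excursions of $S$ between its strict descending ladder times encode i.i.d.\ BHPs, with heights $H_i$. If the $i$-th one occupies the time interval $I_i$, then $H_i$ differs from $2M_1(I_i)$ by at most its width. The first $\lfloor\sqrt n\rfloor$ intervals fill a time of order $n$. After division by $n$, their endpoints (ranked by decreasing length) converge to those of the excursions of $B$ above its infimum before it hits $-2$. By Lemma \ref{lem:basic}.2, for fixed $t$ and small $s$,
\[
\E\max\{M_1(I):I\subset[0,tn],\ |I|\le sn\}\le Ch(sn)\ln(t/s).
\]
Divided by $h(n)$, this vanishes as $n\to\infty$ and then $s\to0$. We may therefore discard the short intervals and approximate the others by intervals with rational rescaled endpoints. By Proposition \ref{prop:conv}, $\max_{i\le\sqrt n}H_i/h(n)$ converges to a limit in $(0,\infty)$.

Consequently $\sqrt n\,\P(H>xh(n))$ has a limit $\psi(x)\in[0,\infty]$ for all but countably many $x$. Replacing $n$ by $\lambda n$ gives $\psi(x)=\sqrt\lambda\,\psi(\lambda^\nu x)$, so $\psi(x)=c_Hx^{-\alpha}$. The limit of the maximum is positive and finite, so $0<c_H<\infty$.
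\end{proof}

\subsection{Recurrence of the UIP}

\begin{theorem}[\textbf{Recurrence of the layer process}]\label{thm:rec}
Almost surely, $(\bar A_n)$ visits every admissible set infinitely often.
\end{theorem}

\begin{proof}
Write $\bar A_T=\{X\}$ and $\Delta_n=R_n-L_n$. For $x\ge1$, let $\tau=T\wedge\inf\{n:\Delta_n\ge x\}$. By \eqref{eq:mart} and \eqref{eq:comp}, $\E\Delta_{n\wedge\tau}=2\E\Lambda_{n\wedge\tau}\le1$. Hence $\P(\tau<T)\le1/x$. Since $\Delta_{n\wedge\tau}\le x+2$,
\[
\E(L_{n\wedge\tau}+R_{n\wedge\tau})^2=\E\Delta_{n\wedge\tau}^2+4\E\Lambda_{n\wedge\tau}\le x+4 .
\]
Fatou's lemma gives $4\E[X^2;\tau=T]\le x+4$, and so $\E[X^2\wedge x^2]\le3x$. It follows that $1-\E\cos(sX)\le C|s|$.

The positions of the successive singleton layers form a symmetric random walk with step $X$. As $\int_{-\pi}^\pi(1-\E\cos(sX))^{-1}ds=\infty$, this walk is recurrent by the Chung--Fuchs criterion. Thus $\{0\}$ is a recurrent state, and irreducibility concludes the proof.
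\end{proof}

\subsection{Sausaging of the UIP+}

\begin{theorem}[\textbf{Sausaging property of the UIP+}]\label{thm:plus}
Almost surely, infinitely many layers $\bar A_n^+$ of the UIP+ are singletons.
\end{theorem}

\begin{proof}
For each kernel, let $T$ be the first positive time at which the chain is a singleton, and call this singleton $\{X\}$. Let $A$ be a possible layer of the UIP+, hence also of the BHP. Started from $A$, the chain $Q$ dies a.s., because the BHP is finite. At each step, moving to a singleton is at least as likely as dying. So $Q_A(T<\infty)\ge1/2$.

By \eqref{eq:kernels}, the $Q$-probability of a path from $A$ to $\{X\}$ is $(X+1)/(\min A+1)$ times its $\bar Q$-probability. Hence $Q_A(T<\infty,\ X+1\le(\min A+1)/4)\le1/4$, and
\[
\bar Q^+_A(T<\infty)=\E^Q_A\Big[\frac{X+2}{\max A+2};\,T<\infty\Big]\ge\frac1{16}\cdot\frac{\min A+1}{\max A+2}.
\]
By L\'evy's zero-one law, the ratio $(\max\bar A_n^++2)/(\min\bar A_n^++1)$ tends to infinity a.s.\ on the event that only finitely many layers are singletons. It thus suffices to show that this ratio is tight.

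We use the mirrored construction of Section \ref{sec:enc} and write $W=W(n)$. By \eqref{eq:ruin}, the excursion from $-k$ is conditioned on an event of probability $\frac{k+1}{k+3}\ge\frac13$. For $k\ge2a\ge2$, it reaches $[-a,0]$ with probability at most
\[
3\Big(\frac2{k-a+2}-\frac2{k+3}\Big)\le\frac{Ca}{k^2}.
\]
Fix a small $\eps>0$ and let $n$ be large. Except with probability $C\eps$, no excursion of index $k\ge\eps W$ reaches $[-\eps^2W,0]$. The earlier excursions build a pyramid of height at most $\sum_{k<\eps W}(H_k+1)$, where $H_k$ is the height built by excursion $k$ alone. By Theorem \ref{thm:tails} and $\alpha<1$, this sum reaches $n$ with probability at most
\[
3\lceil\eps W\rceil\,\E[(H+1)\wedge n]/n\le C\eps .
\]
Therefore $\P(\min\bar A_n^+\le\eps^2W)\le C\eps$.

For the maximum, let $b=\lceil W/\eps\rceil$ and $k=\lceil W/\eps^2\rceil$. The excursions of indices $k,\dots,k+b-1$ are within total variation $2b/k\le C\eps$ of unconditioned ones. Up to this error, the height of the first vertex of excursion $k+b$ dominates $y_{\sigma_b}$ in law. By Lemma \ref{lem:low}, it exceeds $n$ with probability close to $1$ when $\eps$ is small. All later vertices are higher still, so in that case $\max\bar A_n^+\le k+b\le3W/\eps^2$. This proves tightness.
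\end{proof}

\section{Appendix}\label{sec:app}

As in Section \ref{sec:limit}, the walks are coupled so that $S_{\lfloor nt\rfloor}/\sqrt n\to B_t$. The Brownian motion $B$ has variance $v=8/3$ per unit time.

\begin{lemma}[\textbf{Invariance principle for greedy chains}]\label{lem:inv}
Let $u_n$ be stopping times such that $u_n/n$ converges in probability to a finite limit. Take greedy chains at a scale $w\sim\beta\sqrt n$, with $\beta>0$.
\begin{enumerate}
\item For each word $\pi$, $u_n^\pi/n$ converges in probability to a finite limit. This limit has no atoms if $\pi$ ends with $+$.
\item For almost every $t$, $\Ind{u_n\lhd\lfloor nt\rfloor}$ converges in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
The walks restarted at $u_n$ are animal walks, and after rescaling they converge in probability. The argument below uses only this. So we may take $u_n=0$ and treat one letter at a time. For the letter $+$, the limit is a Brownian hitting time, which has no atoms and is independent of the earlier times.

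For the letter $-$, put $J_k=\max\{b:\sigma_b\le k\}$ and $Z_k=S_k+J_k$. The process $Z$ moves like $S$, except that it is sent to $0$ whenever it lands on $-1$. By Lemma \ref{lem:cone}, $0\lhd k$ if and only if $Z_k\ge0$.

Let $f(z)=z$ for $z\ge0$ and $f(z)=2z+2$ for $z\le-1$, so that $f(-1)=f(0)$. Put $Y_k=f(Z_k)$ and $\varsigma(y)=1+\Ind{y<0}$. With $\xi_k=S_{k+1}-S_k$,
\[
Y_{k+1}-Y_k=\varsigma(Y_k)\,\xi_k+(Z_k+\xi_k+2)\Ind{Z_k\ge0>Z_k+\xi_k}.
\]
The undershoots have mean $2$ and variance $2$. So the last term is a martingale increment, and its indicator equals $1$ once per excursion. Thus $Y$ is a martingale, with $|Y_{k+1}-Y_k|\le2|\xi_k|$. Moreover $\E J_k=\E Z_k\le\E|Y_k|\le C\sqrt k$. The sum of the last terms up to time $k$ has second moment at most $2\E[J_k+1]\le C\sqrt k$, so it vanishes under diffusive scaling.

By Burkholder's inequality, the rescaled processes $S$ and $Y$ are tight, with continuous limits and bounded moments. Take a subsequential limit $(B,Y,O)$, where $O$ is the limit of the rescaled time spent by $Y$ below $0$. Then $(B,Y)$ is a continuous martingale with
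\[
\langle B\rangle_t=vt,\qquad\langle B,Y\rangle_t=v(t+O_t),\qquad\langle Y\rangle_t=v(t+3O_t).
\]
Since $d\langle Y\rangle_t\ge v\,dt$, the occupation formula shows that $Y$ spends no time at $0$. Hence $O_t=\int_0^t\Ind{Y_s<0}ds$. The martingale $Y-\int\varsigma(Y)\,dB$ then has zero bracket, that is,
\[
dY=\varsigma(Y)\,dB .
\]

Nakao's theorem \cite{Nakao} gives pathwise uniqueness for such an equation when the coefficient is bounded, bounded away from $0$ and of bounded variation. By the Yamada--Watanabe theorem, $Y$ is a fixed measurable function of $B$. The rescaled discrete process therefore converges to it in probability. So do the rescaled $Z$ and $J$, with limits $Z=Y^+-Y^-/2$ and $J=Z-B$. Since $Z_t\ne0$ for almost every $t$, item 2 follows.

By Tanaka's formula, $J$ is a quarter of the local time of $Y$ at $0$. It is unbounded because $\langle Y\rangle_\infty=\infty$. By scaling, the probability that $J$ stays at a given positive level during an interval of time does not depend on the level. A path has only countably many such levels, so this probability is $0$. Therefore $\sigma_w/n\to\inf\{t:J_t=\beta\}$ in probability.
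\end{proof}

\end{document}
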